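\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=15.2cm,top=3.2cm,bottom=3.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\pH}{{}^p\!H}
\new_command_placeholder
\newcommand{\ddc}{dd^c}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\kk}{\mathbf{k}}
\renewcommand{\P}{\mathbb{P}}

\title{\bf Betti numbers of analytic sets of given volume}
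\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $i$-th Betti number of an analytic set of dimension $m$ and volume $d$ in a compact K\"ahler manifold is $O(d^{1+\min(i,2m-i)})$, whatever its singularities. All these exponents are optimal. The main tool is a B\'ezout inequality for constructible sheaves. It also bounds the topology of singular loci, of suitable analytic sets lying between two Lelong upper-level sets, and of fixed-point sets.
\end{abstract}

\noindent\textbf{\textit{Keywords:}} Betti number, Thom--Milnor inequality, Lelong number, density current, characteristic cycle.

\smallskip
\noindent\textbf{\textit{Mathematics Subject Classification 2020:}} 32Q15, 32U25, 32S60, 14F45.

\section{Introduction}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$. For an irreducible analytic subset $V$ of $X$ we put $\vol(V):=\int_V\omega^{\dim V}$. For an arbitrary analytic subset $W$, we let $\vol(W)$ be the sum of the volumes of its irreducible components. Fix a field $\kk$, and write
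$$b_i(W):=\dim H^i(W,\kk),\qquad b(W):=\sum_i b_i(W).$$

Do and Vu \cite{DV} deduced from a self-intersection inequality for Lelong numbers that $\vol(W)$ bounds the volume of the singular locus of $W$ polynomially. Su and Vu \cite{SV} later sharpened that inequality. Our main result is that $\vol(W)$ bounds the whole cohomology of $W$, with the best exponent in each degree.

\begin{theorem}\label{th-main}
There is a constant $c>0$, depending only on $(X,\omega)$, such that for every analytic subset $W$ of dimension $m$ in $X$ and every $0\le i\le 2m$,
\begin{equation}\label{eq-main}
b_i(W)\le c\,\vol(W)^{1+\min(i,\,2m-i)}.
\end{equation}
In particular $b(W)=O(\vol(W)^{m+1})$.
\end{theorem}

The set $W$ may be singular, reducible and of mixed dimension. The constant does not depend on $\kk$, but it is not explicit. None of the exponents can be lowered, see Example \ref{ex-optimal}.

The compactness of cycle spaces \cite{Fujiki} and Thom's isotopy lemma show that $b(W)$ is bounded by some function of $\vol(W)$, but they give no rate. We know of no earlier polynomial bound when $X$ is not projective. As far as we know, the following special case is also new.

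\begin{corollary}\label{cor-proj}
Let $W\subset\P^N$ be an algebraic set of dimension $m$ whose irreducible components have total degree $d$. Then $b_i(W)\le c_m\,d^{1+\min(i,2m-i)}$ for $0\le i\le 2m$, where $c_m$ depends only on $m$.
\end{corollary}

The classical inequalities of Milnor \cite{Milnor} and Thom \cite{Thom} involve the degree $d$ of defining equations and the ambient dimension $N$. Their modern forms have order $d^N$, see \cite{WZ}. After a generic projection they give $b(W)=O(d^{2m+1})$ in Corollary \ref{cor-proj}. The order $d^{m+1}$ was known for smooth varieties \cite{LV,Zak} and for hypersurfaces \cite{MPT}. Hypersurfaces of a fixed singular variety are treated in \cite{PZZ}.

Our method also gives topological versions of the results of \cite{DV}. For a closed positive $(p,p)$-current $T$, let $\|T\|:=\int_XT\wedge\omega^{n-p}$, and let $E_t(T)$ be the set where the Lelong number $\nu(T,\cdot)$ is at least $t$.

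\begin{corollary}\label{cor-lelong}
There is a constant $c>0$, depending only on $(X,\omega)$, with the following properties. In both, $W$ is an arbitrary analytic subset of dimension $m$.
\begin{enumerate}
\item[(i)] We have $b(\Sing W)+b(\Reg W)\le c\,\vol(W)^{m+1}$.
\item[(ii)] For every closed positive $(p,p)$-current $T$ with $1\le p\le n-1$ and every $t>0$, there is an analytic set $Z$, independent of $W$, such that $E_{nt}(T)\subset Z\subset E_t(T)$ and
$$b(Z\cap W)\le c\,\vol(W)\big(\vol(W)+\|T\|/t\big)^m.$$
\end{enumerate}
\end{corollary}

One cannot take $Z=E_t(T)$ in (ii), see Example \ref{ex-level}.

These statements come from a more precise one about sheaves. Fix a Hermitian norm on $T^*X$. The form $\xi:=\ddc\log(1+|v|^2)^{1/2}$ on $T^*X$ extends smoothly to $\overline{T^*X}:=\P(T^*X\oplus\C)$. After multiplying $\omega$ by a constant, we assume that $\xi+\omega/2$ is K\"ahler and that all nonempty analytic subsets of $X$ have volume at least $1$. For $D\ge1$ put $\Omega_D:=\xi+D\omega$.

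A perverse sheaf $P$ of $\kk$-vector spaces on $X$ has a characteristic cycle
$$\CC(P)=\sum_S m_S(P)\,[T^*_SX].$$
Here $T_S^*X$ is the conormal variety of an irreducible analytic set $S$, and $m_S(P)\ge0$ is the dimension of the normal Morse group along $S$. For such a $P$, and for a bounded constructible complex $K$ with perverse cohomology sheaves $\pH^aK$, we define
$$|P|_D:=\int_{\CC(P)}\Omega_D^n,\qquad \|K\|_D:=\sum_aD^{-a}\,|\pH^aK|_D.$$
We write $\kk_W$ for the constant sheaf on $W$, extended by zero.

\begin{theorem}\label{th-sheaf}
There is a constant $c>0$, depending only on $(X,\omega)$ and the chosen norm, such that for every $D\ge1$:
\begin{enumerate}
\item[(i)] $\dim H^i(X,P)\le c\,D^{-|i|}\,|P|_D$ for every perverse sheaf $P$ and every $i$;
\item[(ii)] $\|K\otimes L\|_D\le c\,\|K\|_D\|L\|_D$ for all bounded constructible complexes $K$ and $L$;
\item[(iii)] $\|\kk_W\|_D\le c\,\vol(W)$ for every analytic subset $W$ with $\vol(W)\le D$.
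\end{enumerate}
\end{theorem}

Part (iii) contains a self-intersection inequality in which Morse groups take the place of Lelong numbers:
$$\sum_{\dim S=l}m_S(\pH^a\kk_W)\vol(S)=O\big(\vol(W)^{1+a-l}\big).$$
For $X=\P^n$ and $D=1$, part (ii) is essentially the bilinear estimate of Sawin's quantitative sheaf theory \cite{QST}. Its uniformity in $D$ is what produces the optimal exponents. Here is an application to dynamics, where $\Gamma_f\subset X\times X$ denotes the graph of $f$.

\begin{corollary}\label{cor-dyn}
There is $c>0$ such that $b(\Fix f)\le c\,\vol(\Gamma_f)$ for every holomorphic map $f:X\to X$. Consequently
$$\limsup_{N\to\infty}\frac1N\log b(\Fix f^N)\le h_{\rm top}(f).$$
If $f$ is dominant meromorphic and $A\subset X\times X$ is analytic, then $b(\Gamma_{f^N}\cap A)$ grows at most exponentially in $N$.
\end{corollary}

The entropy bound for the number of isolated periodic points is due to Dinh, Nguy\^en and Truong \cite{DNT}. The last assertion is the type of growth studied by Arnold \cite{Arnold} for generic smooth data. Here no genericity is needed.

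There are two obstacles to proving Theorem \ref{th-main}. First, $X$ may contain no hypersurface, and B\'ezout's inequality is false for local equations. We use random elements of local weighted Bergman spaces in place of polynomials. Their jets are comparable from one chart to another, as in Demailly's regularization \cite{De92}, and this restores B\'ezout's inequality on average.

Second, stratifying $W$ by successive singular loci is too costly: the exponent obtained for them in \cite{DV} is $1+(m+2)^m$. We instead estimate the intersection complex of $W$, and recover $\kk_W$ from its tensor powers. This is a form of cohomological descent, which was used to bound Betti numbers in \cite{GVZ}. The averaging of Morse functions in the proof of Theorem \ref{th-sheaf}(i) goes back to Chern and Lashof \cite{CL}.

Our method does not seem to answer the following related question.

\begin{problem}
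Is there a constant $c$ such that the analytic subsets of $X$ of volume at most $d$ have at most $\exp(cd^{\,c})$ homeomorphism types?
\end{problem}

\section{Proofs of Theorem \ref{th-main} and its consequences}

The letter $C$ and the symbol $\lesssim$ refer to constants depending only on $(X,\omega)$ and on auxiliary data fixed once and for all. We use $\ddc=\frac i\pi\partial\bar\partial$. For a conic Lagrangian cycle $\Lambda$ we put $|\Lambda|_D:=\int_\Lambda\Omega_D^n$. Our normalization gives
\begin{equation}\label{eq-omega}
\Omega_1\le\Omega_D,\qquad D\omega\le2\Omega_D,\qquad \Omega_{tD}\le2t\,\Omega_D\quad(t\ge1).
\end{equation}
So multiplying $D$ by a constant, or changing $\omega$ and the norm, changes $|\Lambda|_D$ by a bounded factor.

We start with standard facts on perverse sheaves, see \cite{GM,KS,Schurmann}. For a locally closed constructible set $A$, we write $K_A$ for the restriction of $K$ to $A$, extended by zero.
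\begin{enumerate}
\item[(F1)] The numbers $m_S$ are additive in short exact sequences and are unchanged by closed embeddings. Hence $K\mapsto m_S(\pH^aK)$ and $K\mapsto\|K\|_D$ are subadditive in distinguished triangles. If $P$ and $P'$ are perverse, so is $P\boxtimes P'$, and its cycle is $\CC(P)\times\CC(P')$.
\item[(F2)] Let $Y$ be a closed submanifold of codimension $b$, transverse to a Whitney stratification adapted to $P$. Then $P_Y[-b]$ is perverse, with cycle $\sum m_S(P)[T^*_{S\cap Y}X]$.
\item[(F3)] Let $G$ be holomorphic on an open set $U$. Let $K$ be constructible on $U$ and perverse on $\{G\ne0\}$, with cycle $\sum m_S[T^*_SU]$ there. Then $K_{\{G\ne0\}}$ is perverse on $U$, and
$$\CC(K_{\{G\ne0\}})=\lim_{s\to0}\sum m_S\,[T^*_SU+s\,dG/G].$$
The formula is Ginsburg's \cite[Theorem 3.2]{Ginsburg}. It involves only the Euler characteristics of stalks, so it holds over any field and for both extensions $j_!$ and $Rj_*$.
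\item[(F4)] Let $f$ be a smooth real function on $X$ such that the graph of $\partial f$ meets the conormal bundles of the strata transversally, at nondegenerate covectors. Then $\dim H^i(X,P)$ is at most the sum of the numbers $m_S(P)$ over the critical points of the functions $f|_S$ whose Morse index is $\dim S+i$.
\item[(F5)] A complex with no cohomology sheaves in degrees $<a$ has no perverse cohomology in degrees $<a$. The perverse cohomology of $\kk_W$ lies in degrees $0,\ldots,\dim W$. If $V$ is irreducible of dimension $m$, its intersection complex $\IC_V$ is a simple perverse sheaf. The complex $\IC_V[-m]$ has no cohomology sheaves in negative degrees, and there is a morphism $\kk_V\to\IC_V[-m]$ which is injective on stalks.
\end{enumerate}

We use B\'ezout's inequality in the following form.

\begin{lemma}\label{le-bezout}
Let $A$ be an analytic set of pure dimension $q$ in a compact K\"ahler manifold. Let $\theta_1,\ldots,\theta_q$ be smooth closed semipositive $(1,1)$-forms, and let $u_j$ be $\theta_j$-psh. If the $u_j$ are finite and smooth on an open subset $O$ of $\Reg A$, then
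$$\int_O\bigwedge_j(\theta_j+\ddc u_j)\le\int_A\bigwedge_j\theta_j.$$
\end{lemma}

\begin{proof}
The functions $\max(u_j,-t)$ are bounded and $\theta_j$-psh. Their Bedford--Taylor product with $[A]$ has mass $\int_A\bigwedge\theta_j$. It agrees with the integrand on the open subset of $O$ where all $u_j>-t$. Let $t\to\infty$.
\end{proof}

\begin{lemma}\label{le-conormal}
If $V$ is irreducible of dimension $m$ and $D\ge\vol(V)$, then $|T^*_VX|_D\lesssim\vol(V)D^m$.
\end{lemma}

\begin{proof}
Put $d:=\vol(V)$ and $e_j:=\int_{T^*_VX}\omega^j\wedge\Omega_1^{n-j}$. Then $e_j=0$ for $j>m$ and $e_m=d$. We may assume $m\ge1$, and we claim that $e_{m-1}\lesssim d^2$.

By \cite[Theorem 4.6]{DS18}, a tangent current to $[V\times V]$ along the diagonal is a closed positive current on $\P(TX\oplus\C)$ of mass $\lesssim d^2$. Over $\Reg V$ it is the current of integration on the tangent bundle of $\Reg V$. So the closure $\overline{TV}$ of that bundle has volume $\lesssim d^2$.

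Choose a resolution $\hat V\to V$ on which this bundle extends to a subbundle $\hat T$ of the pull-back of $TX$. If $F$ is a bundle of rank $r$ on $\hat V$, then $c_1(\mathcal O(1))^{r+1}$ on $\P(F\oplus\C)$ pushes forward to $-c_1(F)$. Taking $F=\hat T$, we get $|\int_{\hat V}c_1(\hat T)\wedge\omega^{m-1}|\lesssim\vol(\overline{TV})\lesssim d^2$. Taking for $F$ the annihilator of $\hat T$, we get
$$e_{m-1}=\int_{\hat V}\big(c_1(X)-c_1(\hat T)\big)\wedge\omega^{m-1}+(n-m+1)d\lesssim d^2.$$

Now apply the Khovanskii--Teissier inequalities \cite[Section 5]{De93} to the nef classes $\omega$ and $\Omega_1$, on a resolution of the closure of $T^*_VX$. They give $e_j^2\ge e_{j-1}e_{j+1}$. Hence $e_{j-1}/e_j\le e_{m-1}/e_m\lesssim d$ for $1\le j\le m$, and so $e_j\lesssim d^{m-j+1}$. Finally $|T_V^*X|_D\lesssim\sum_je_jD^j\lesssim dD^m$.
\end{proof}

For a quasi-psh function $\psi$, let $Z(\psi)$ be the analytic set of points near which $e^{-2\psi}$ is not integrable. A $\delta\omega$-psh function $\psi$ will play the role of a system of equations of degree $\delta$ for $Z(\psi)$.

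\begin{lemma}\label{le-psi}
{\rm(a)} For $T$ and $t$ as in Corollary \ref{cor-lelong}, there is a $\delta\omega$-psh function $\psi$ with $1\le\delta\lesssim1+\|T\|/t$ and $E_{nt}(T)\subset Z(\psi)\subset E_t(T)$.

{\rm(b)} For a nonempty analytic set $W$, there is a $\delta\omega$-psh function $\psi$ with $1\le\delta\lesssim\vol(W)$ and $Z(\psi)=\Sing W$.
\end{lemma}

\begin{proof}
(a) By \cite[Theorem 3.1]{Vigny}, there is a closed positive $(1,1)$-current of mass $\lesssim\|T\|$ with the same Lelong numbers as $T$. Write it as $\theta+\ddc u$ with $\theta$ harmonic, so that $\theta\le C\|T\|\omega$, and take $\psi:=u/t$. The inclusions follow from Skoda's integrability criterion \cite{Skoda}.

(b) We may assume that $W$ is singular. Apply \cite{Vigny} to its components of positive dimension and add the results. We get a closed positive $(1,1)$-current $T$ of mass $\lesssim\vol(W)$, whose Lelong numbers are $\ge2$ on $\Sing W$ and $\le1$ elsewhere. By \cite[Theorem 1.1]{De92}, there is a closed positive $(1,1)$-current $T'$ of mass $\lesssim\vol(W)$ with $\nu(T',\cdot)=\max(\nu(T,\cdot)-1,0)$. Apply (a) to $T'$ with $t=1/n$.
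\end{proof}

Fix finitely many triples of concentric coordinate balls $U'_\alpha\Subset U_\alpha\Subset U''_\alpha$, each relatively compact in its chart, such that the $U'_\alpha$ cover $X$. Let $J_x=\C\oplus T^*_xX$ be the space of $1$-jets at $x$, and write $jG=(G,dG)$.

\begin{lemma}\label{le-bergman}
Let $\psi$ be $\delta\omega$-psh with $\delta\ge1$, and put $Z:=Z(\psi)$. For each $\alpha$ there is a finite family $(F_{\alpha,i})_i$ of holomorphic functions on $U''_\alpha$, vanishing on $Z$, whose jets span $J_x$ for all $x\in U_\alpha\setminus Z$. These families can be chosen so that
\begin{equation}\label{eq-compare}
\sum_i|\ell(jF_{\alpha,i}(x))|^2\le e^{C\delta}\sum_i|\ell(jF_{\beta,i}(x))|^2
\end{equation}
for every $x\in U_\alpha\cap U_\beta$ and every linear form $\ell$ on $J_x$.
\end{lemma}

\begin{proof}
The function $\psi_\alpha:=\psi+C\delta|z|^2$ is psh on $U''_\alpha$. Let $\mathcal H_\alpha$ be the Hilbert space of holomorphic functions on $U''_\alpha$ that are square integrable against $e^{-2\psi_\alpha}$. Its elements vanish on $Z$.

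Let $x\in U_\beta$, and let $G$ be holomorphic on a ball $B(x,\rho)\subset U''_\beta$. Take a cut-off function $\chi$ supported in this ball and equal to $1$ on $B(x,\rho/2)$. Solve $\bar\partial h=G\bar\partial\chi$ on $U''_\beta$ by H\"ormander's theorem, with the weight $e^{-2\psi_\beta}|z-x|^{-2n-2}$. Then $h$ vanishes to order two at $x$. So $\chi G-h$ has the same jet as $G$ at $x$, and its norm in $\mathcal H_\beta$ is at most $C(\rho)$ times the weighted norm of $G$ on $B(x,\rho)$.

For $x\notin Z$ and small $\rho$, this shows that the jets of $\mathcal H_\beta$ span $J_x$. Next take $\rho$ fixed and $G\in\mathcal H_\alpha$. Since $|\psi_\alpha-\psi_\beta|\lesssim\delta$, we get \eqref{eq-compare} for orthonormal bases $(F_{\alpha,i})_i$. Indeed, the two sums are the squared norms of $G\mapsto\ell(jG(x))$ on $\mathcal H_\alpha$ and $\mathcal H_\beta$.

It remains to truncate the bases. On a ball $B$ with $U_\alpha\Subset B\Subset U''_\alpha$, the $jF_{\alpha,i}$ generate a coherent subsheaf of $\mathcal O^{n+1}$, and the first $N_0$ of them suffice for some $N_0$. Let $G$ be a unit vector orthogonal to the first $N$ basis elements. Then $jG$ is a section of this subsheaf, and it is uniformly small on $B$ when $N$ is large. By Cartan's theorem B and the open mapping theorem, for large $N$ we can write $jG=\sum_{i\le N_0}g_i\,jF_{\alpha,i}$ with $\sum|g_i|^2\le1$ on $U_\alpha$. So on $U_\alpha$ the terms with $i>N$ in \eqref{eq-compare} contribute no more than the first $N_0$. Discarding them costs a factor $2$.
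\end{proof}

Below, all Gaussian variables are standard and complex, and $\E$ denotes expectation.

\begin{lemma}\label{le-kacrice}
Let $M$ be a complex manifold and $H$ a Hermitian space of finite dimension. Let $g_1,\ldots,g_r:M\to H^*$ be holomorphic maps which are linearly independent at every point. For a Gaussian vector $G\in H$, put $M_G:=\{g_1(G)=\cdots=g_r(G)=0\}$. Then for every continuous strongly positive form $\Phi$ of complementary degree,
$$\E\int_{M_G}\Phi\le C_r\int_M\ddc\log\|g_1\|\wedge\big(\ddc\log\|g_1\wedge\cdots\wedge g_r\|\big)^{r-1}\wedge\Phi,$$
where $C_r$ depends only on $r$.
\end{lemma}

\begin{proof}
Fix $y\in M$. After a constant triangular change of the $g_k$, which affects neither side, the vectors $g_k(y)$ are orthonormal. Let $H_y\subset H$ be their common kernel. By the Kac--Rice formula (see e.g.\ \cite{BSZ}), the current $\E[M_G]$ is a smooth form. Its value at $y$ is a constant times the expectation of $\bigwedge_k i\,\partial g_k(G)\wedge\overline{\partial g_k(G)}$, with $G$ Gaussian in $H_y$.

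Write $\partial g_k(G)=\sum_j\gamma_j\eta_{kj}$, where the $\gamma_j$ are orthonormal coordinates on $H_y$. For every tensor $A$ we have
$$\E\Big|\sum A_{j_1\ldots j_r}\gamma_{j_1}\cdots\gamma_{j_r}\Big|^2\le r!\sum|A_{j_1\ldots j_r}|^2.$$
So on every complex $r$-plane the expectation is at most $r!\,\Xi_1\wedge\cdots\wedge\Xi_r$, where $\Xi_k:=\sum_ji\,\eta_{kj}\wedge\bar\eta_{kj}$. At $y$ we have
$$\sum_k\Xi_k=i\partial\bar\partial\log\|g_1\wedge\cdots\wedge g_r\|^2,\qquad \Xi_1\le i\partial\bar\partial\log\|g_1\|^2,$$
the last inequality because $H_y\subset\ker g_1(y)$. The lemma follows.
\end{proof}

\begin{lemma}\label{le-limit}
In the situation of {\rm(F3)}, the part of $\CC(K_{\{G\ne0\}})$ lying over $\{G=0\}$ is at most
$$\lim_{\epsilon\to0}\sum m_S\,[T^*_{S\cap\{G=\epsilon\}}U],$$
where $\epsilon$ avoids a countable set.
\end{lemma}

\begin{proof}
We treat each $S$ separately. If $G$ is a nonzero constant on $S$, then $S$ contributes nothing. Otherwise, consider the covectors $v+t\,dG(x)$, where $t\in\C$, $v\in T^*_SU$ lies over $x\in\Reg S$, and $G$ and $d(G|_S)$ do not vanish at $x$. Their closure $R$ is an analytic set of dimension $n+1$, and $t$ is a meromorphic function on it.

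The generic level sets of $G$ on $R$ are the cycles $T^*_{S\cap\{G=\epsilon\}}U$. Those of $tG$ are the cycles $T^*_SU+s\,dG/G$. So the two limits are the images of the zero divisors of $G$ and of $tG$ on the normalization of $R$.

Let $E$ be a prime divisor of this normalization lying over $\{G=0\}$. If $t$ vanished along $E$, the image of $E$ would lie in $T^*_SU\cap\{G=0\}$, which has dimension less than $n$. This is impossible, so $\operatorname{ord}_E(tG)\le\operatorname{ord}_E(G)$.
\end{proof}

The following proposition is the key estimate.

\begin{proposition}\label{pr-key}
Let $1\le\delta\le D$, let $\psi$ be $\delta\omega$-psh, and put $Z:=Z(\psi)$. Let $P$ be perverse, and let $\Lambda$ be the sum of the terms of $\CC(P)$ with $S\not\subset Z$.
\begin{enumerate}
\item[(a)] The perverse cohomology of $P_Z$ lies in degrees $-n-1,\ldots,0$. The sheaf $\pH^0(P_Z)$ is a quotient of $P$, and
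$$|\pH^{-a}(P_Z)|_D\lesssim(\delta/D)^a\,|\Lambda|_D\qquad\text{for }a\ge1.$$
\item[(b)] If $P$ has no nonzero quotient supported in $Z$, then $|P|_D\lesssim|\Lambda|_D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $B_a:=\pH^{1-a}(P_{X\setminus Z})$, and let $\Lambda_a$ be the part of $\CC(B_a)$ lying over $Z$. We will show that $B_a=0$ unless $1\le a\le n+1$, and that
\begin{equation}\label{eq-goal}
|\Lambda_a|_D\lesssim(\delta/D)^a\,|\Lambda|_D.
\end{equation}
This is enough. Indeed, the triangle $P_{X\setminus Z}\to P\to P_Z$ then shows that $P_Z$ has no perverse cohomology in positive degrees, that $\pH^{-a}(P_Z)\subset B_a$ for $a\ge1$, and that $\pH^0(P_Z)$ is the cokernel of $B_1\to P$. In case (b) this cokernel is zero, so $\CC(P)\le\Lambda+\Lambda_1$.

\medskip
\noindent\textbf{Step 1.} We reduce \eqref{eq-goal} to an estimate for random complete intersections. Fix $\alpha$ and a Whitney stratification adapted to $P$. Let $G_1,\ldots,G_{n+1}$ be independent Gaussian linear combinations of the functions $F_{\alpha,i}$ of Lemma \ref{le-bergman}. Put $Y_0:=U_\alpha$ and $Y_b:=\{G_1=\cdots=G_b=0\}\subset U_\alpha$.

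By Sard's theorem, almost surely each $Y_b\setminus Z$ is smooth of codimension $b$ and transverse to the strata. In particular $Y_{n+1}=Z\cap U_\alpha$. By (F2) and (F3), the complex
$$P_b:=P_{Y_{b-1}\setminus Y_b}[1-b]$$
is perverse on $U_\alpha$. There $P_{X\setminus Z}$ is an iterated extension of the $P_b[b-1]$, $1\le b\le n+1$. Hence $B_a$ vanishes unless $1\le a\le n+1$, and in that case it is a subquotient of $P_a$ on $U_\alpha$.

Let $\gamma$ be one more independent Gaussian variable. For $\epsilon>0$ and a stratum $S$, let $N_{S,\epsilon}$ be the conormal bundle of
$$(S\cap U'_\alpha\setminus Z)\cap\{G_1=\cdots=G_{a-1}=G_a+\epsilon\gamma=0\}.$$
This intersection is almost surely transverse. We apply Lemma \ref{le-limit} to $P_a$ and $G_a$, and let $\epsilon$ tend to $0$ along a sequence. Lower semicontinuity of mass on open sets and Fatou's lemma give
$$\int_{\Lambda_a\cap T^*U'_\alpha}\Omega_D^n\le\liminf_{\epsilon\to0}\sum_{S\not\subset Z}m_S(P)\ \E\int_{N_{S,\epsilon}}\Omega_D^n.$$
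The $U'_\alpha$ cover $X$, so it suffices to prove, uniformly in $S$ and $\epsilon$, that
\begin{equation}\label{eq-average}
\E\int_{N_{S,\epsilon}}\Omega_D^n\lesssim(\delta/D)^a\,|T^*_SX|_D.
\end{equation}

\noindent\textbf{Step 2.} We bound the expectation by a Monge--Amp\`ere integral. Note that $G_a+\epsilon\gamma$ is the Gaussian combination of the family $(F_{\alpha,i})_i$ enlarged by the constant function $\epsilon$. The families enlarged in this way still satisfy \eqref{eq-compare}, with the same constant. From now on we write $G_a$ for $G_a+\epsilon\gamma$.

For $1\le b\le a$ and each chart $\beta$, let $(F_i)$ be the family of that chart, enlarged if $b=a$. We define psh functions on $U_\beta$ and $T^*U_\beta$ by
$$\varphi_{\beta,b}:=\frac12\log\sum_i|F_i|^2,\qquad
w_{\beta,b}(x,v):=\frac12\log\sum_{i_1<\cdots<i_n}\big|\det\big(jF_{i_1},\ldots,jF_{i_n},(0,v)\big)\big|^2.$$
Let $M$ be the set of tuples $(v_0,\ldots,v_a)$ of covectors at a common point $x\in S\cap U'_\alpha\setminus Z$, with $v_0$ conormal to $S$ and $v_1,\ldots,v_a\ne0$. It is a manifold of dimension $(a+1)n$. Put $\sigma:=v_0+\cdots+v_a$. Consider the subset of $M$ defined by
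\begin{equation}\label{eq-incidence}
jG_b(x)\in\C\,(0,v_b),\qquad 1\le b\le a.
\end{equation}
Almost surely, $\sigma$ maps it isomorphically onto an open subset of full measure in $N_{S,\epsilon}$.

For each $b$, condition \eqref{eq-incidence} consists locally of $n$ independent linear equations $g_1,\ldots,g_n$ on $G_b$, the first being $G_b(x)=0$. We have $\log\|g_1\|=\varphi_{\alpha,b}$. By the Cauchy--Binet formula, $\log\|g_1\wedge\cdots\wedge g_n\|$ differs from $w_{\alpha,b}(x,v_b)$ by a pluriharmonic function. Applying Lemma \ref{le-kacrice} successively to $G_a,\ldots,G_1$, we get
\begin{equation}\label{eq-MA}
\E\int_{N_{S,\epsilon}}\Omega_D^n\lesssim\int_M\sigma^*\Omega_D^n\wedge\bigwedge_{b=1}^a\Big(\ddc\varphi_{\alpha,b}\wedge\big(\ddc w_{\alpha,b}(x,v_b)\big)^{n-1}\Big).
\end{equation}

\noindent\textbf{Step 3.} We bound this local integral by a global one. Let $(u_\beta)_\beta$ be either $(\varphi_{\beta,b})_\beta$ or $(w_{\beta,b})_\beta$. Gram determinants increase with the Hermitian form that defines them. So \eqref{eq-compare} gives a constant $C_1$ with $u_\beta\le u_{\beta'}+C_1\delta$ over $U_\beta\cap U_{\beta'}$.

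Fix smooth functions $0\le\chi_\beta\le1$ with compact support in $U_\beta$ and equal to $1$ on $U'_\beta$. Put $\kappa_\alpha:=4$ and $\kappa_\beta:=2$ for $\beta\ne\alpha$. Over a point $x\in X$ define
$$\tilde u:=\max_{\beta:\,x\in U_\beta}\big(u_\beta+\kappa_\beta C_1\delta\chi_\beta\big).$$
Near $\partial U_\beta$ the term of index $\beta$ is dominated by another term. Hence $\ddc\tilde u\ge-C\delta\omega$. Moreover $\tilde u-u_\alpha$ is constant over $U'_\alpha$. This gives functions $\tilde\varphi_b$ on $X$ and $\tilde w_b$ on $T^*X$.

Let $Y$ be the fibre product over $X$ of $a+1$ copies of $\overline{T^*X}$. Let $A\subset Y$ be the preimage of the closure of $T^*_SX$ under the first projection. Put $h(v):=\log(1+|v|^2)^{1/2}$, let $\xi_b$ be the form $\xi$ on the factor of index $b$, and let $\theta:=\sum_{b=0}^a(\xi_b+D\omega)$. The functions
$$\tilde w_b(x,v_b)-h(v_b)\qquad\text{and}\qquad h(\sigma)-\sum_{b=0}^ah(v_b)$$
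are bounded above. So they extend to $Y$, as a $(\xi_b+CD\omega)$-psh and a $\theta$-psh function respectively. Here we used $\delta\le D$. On $M$, the positive closed forms they define dominate $\ddc w_{\alpha,b}$ and $\sigma^*\Omega_D$. Likewise $\ddc\varphi_{\alpha,b}\le C\delta\omega+\ddc\tilde\varphi_b$ on $M$. By Lemma \ref{le-bezout} and \eqref{eq-omega}, the right side of \eqref{eq-MA} is
$$\lesssim\int_A(\delta\omega)^a\wedge\theta^{(a+1)n-a}\lesssim(\delta/D)^a\int_A\theta^{(a+1)n}.$$
Expand the last power and integrate along the fibres of the last $a$ factors. Monomials in $\xi_1,\ldots,\xi_a$ push forward to fixed smooth forms on $X$, which are bounded by powers of $\omega$. By \eqref{eq-omega}, each resulting term is $\lesssim|T^*_SX|_D$. This proves \eqref{eq-average}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-sheaf}]
We prove the three assertions in turn.

\medskip
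\noindent\textbf{Step 1.} We prove (i). Fix a smooth embedding $X\subset\R^N$, and put $f_y(x):=\langle y,x\rangle$ for $y$ in the unit ball of $\R^N$. The map $(x,y)\mapsto\partial f_y(x)$ is a submersion to $T^*X$ with bounded image. So (F4) applies to $f_y$ for almost every $y$.

Let $E$ be a Borel subset of $T^*_SX$. Its preimage under this submersion has $N$-dimensional measure $\lesssim\int_E\Omega_1^n$. Projecting to $\R^N$, we obtain
\begin{equation}\label{eq-crofton}
\int_{|y|\le1}\#\big(E\cap\operatorname{graph}\partial f_y\big)\,dy\lesssim\int_E\Omega_1^n.
\end{equation}

Let $s:=\dim S$, and let $x$ be a critical point of $f_y|_S$ of index $s+i$. Put $v:=\partial f_y(x)$ and $l:=|i|$. Work in a chart $U'_\alpha$, and let $Q$ be the complex symmetric bilinear form on $T_xS$ obtained by pairing $v$ with the Euclidean second fundamental form of $S$. The Hessian of $f_y|_S$ is $2\operatorname{Re}Q(u,u)+O(|u|^2)$, with a uniform error term. The tangent space of $T^*_SX$ at $(x,v)$ is
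$$\{(u,\eta):\ u\in T_xS,\ \eta|_{T_xS}=-Q(u,\cdot)\}.$$

The eigenvalues of $\operatorname{Re}Q$ are $\pm\lambda_1,\ldots,\pm\lambda_s$, where the $\lambda_k$ are the singular values of $Q$. So the index and the coindex are both at least the number of $\lambda_k$ exceeding a uniform constant $C$. As the smaller of them is $s-l$, at least $l$ of the $\lambda_k$ are at most $C$. The tangent space above therefore contains a complex subspace of dimension $l$ on which $\Omega_1\lesssim\omega$. It follows that $(x,v)$ belongs to the set
$$E_l:=\{\text{smooth points of }T^*_SX\text{ at which }\Omega_1^n\le C'\omega^l\wedge\Omega_1^{n-l}\text{ on }T^*_SX\},$$
for a uniform constant $C'$. This set does not depend on $y$. By (F4), \eqref{eq-crofton} and \eqref{eq-omega},
$$\dim H^i(X,P)\lesssim\int_{\CC(P)}\omega^l\wedge\Omega_1^{n-l}\lesssim D^{-l}|P|_D.$$

\noindent\textbf{Step 2.} We prove (ii). By (F1) we may assume that $K$ and $L$ are perverse. Up to constants, the form that defines $|\cdot|_D$ on $X\times X$ is
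$$\widehat\Omega_D:=\ddc\hat h+CD(\omega+\omega'),\qquad\hat h:=\log(1+|v|^2+|v'|^2)^{1/2},$$
where primes refer to the second factor. The function $\hat h-h(v)-h(v')$ is bounded above. So Lemma \ref{le-bezout} on $\overline{T^*X}\times\overline{T^*X}$ gives
$$|K\boxtimes L|_D\lesssim|K|_D\,|L|_D.$$
By Lemma \ref{le-psi}(a), the diagonal $\Delta$ equals $Z(\psi)$ for a fixed quasi-psh function $\psi$ on $X\times X$. Apply Proposition \ref{pr-key}(a) with $\delta$ fixed, after multiplying $D$ by $\delta$. We get
$$\|(K\boxtimes L)_\Delta\|_D\lesssim|K\boxtimes L|_D.$$

The complex $(K\boxtimes L)_\Delta$ is $K\otimes L$, viewed on $X\times X$. It remains to compare volumes on $X$ and on $X\times X$. If $S\subset X\simeq\Delta$, its conormal variety in $X\times X$ is $\widehat\Lambda=\{(v,v'):v+v'\in T^*_SX\}$. Integrating along the fibres of $(v,v')\mapsto v+v'$, we find
$$|T^*_SX|_D=\int_{\widehat\Lambda}\Omega_D(v+v')^n\wedge\Omega_D(v)^n\lesssim\int_{\widehat\Lambda}\widehat\Omega_D^{2n}.$$
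The inequality is Lemma \ref{le-bezout}, because $h(v+v')-\hat h$ and $h(v)-\hat h$ are bounded above. This proves (ii).

\medskip
\noindent\textbf{Step 3.} We prove (iii). Put $d:=\vol(W)\le D$ and $m:=\dim W$. Let $V$ be an irreducible component of $W$. By Lemma \ref{le-psi}(b), $\Sing V=Z(\psi)$ for a $\delta\omega$-psh function $\psi$ with $\delta\lesssim D$. The sheaf $\IC_V$ has no nonzero quotient supported in $\Sing V$. The part of its cycle that does not lie over $\Sing V$ is $T^*_VX$. Proposition \ref{pr-key}(b) and Lemma \ref{le-conormal} therefore give
$$|\IC_V|_D\lesssim|T^*_VX|_D\lesssim\vol(V)D^{\dim V}.$$
So the complex $K:=\bigoplus_V\IC_V[-\dim V]$ satisfies $\|K\|_D\lesssim d$.

By (F5) there is a morphism $\kk_W\to K$ which is injective on stalks. Its cone $Q$ is supported on $W$ and has no cohomology sheaves in negative degrees. Put $A_0:=\kk_W$ and $A_j:=Q^{\otimes j}[-j]$. Tensoring the triangle $Q[-1]\to\kk_W\to K$ with $A_j$ gives distinguished triangles
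\begin{equation}\label{eq-descent}
A_{j+1}\to A_j\to K\otimes A_j.
\end{equation}
We claim that
\begin{equation}\label{eq-powers}
\|K^{\otimes i}\otimes A_j\|_D\lesssim d^{\,i}\qquad\text{for }i\ge1,\ i+j\le m+1.
\end{equation}
For $j=0$ this follows from (ii). Tensoring \eqref{eq-descent} with $K^{\otimes i}$ and rotating, we get
$$\|K^{\otimes i}\otimes A_{j+1}\|_D\le\|K^{\otimes i}\otimes A_j\|_D+D^{-1}\|K^{\otimes(i+1)}\otimes A_j\|_D.$$
Since $d\le D$, the claim follows by induction on $j$.

The complex $A_{m+1}$ has no cohomology sheaves in degrees $\le m$. By (F5) it has no perverse cohomology in these degrees either. So \eqref{eq-descent} and (F1) give, for all $S$ and all $a\le m$,
$$m_S(\pH^a\kk_W)\le\sum_{j=0}^m m_S\big(\pH^a(K\otimes A_j)\big).$$
The left side vanishes for $a>m$. Thus $\|\kk_W\|_D\le\sum_{j=0}^m\|K\otimes A_j\|_D\lesssim d$ by \eqref{eq-powers}.
\end{proof}

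\begin{proof}[Proof of Theorem \ref{th-main}]
Take $D=d:=\vol(W)$. By Theorem \ref{th-sheaf}(iii), we have $|\pH^a\kk_W|_d\lesssim d^{1+a}$. The perverse spectral sequence and Theorem \ref{th-sheaf}(i) give
$$b_i(W)\le\sum_{a=0}^m\dim H^{i-a}(X,\pH^a\kk_W)\lesssim\sum_{a=0}^md^{\,1+a-|i-a|}.$$
Since $a-|i-a|=\min(i,2a-i)\le\min(i,2m-i)$, this proves \eqref{eq-main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-proj}]
If $N>2m+1$, a generic linear projection maps $W$ homeomorphically onto an algebraic subset of $\P^{2m+1}$ of the same degree. Otherwise embed $\P^N$ linearly in $\P^{2m+1}$. Now apply Theorem \ref{th-main} to $X=\P^{2m+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-lelong}]
Let $Z=Z(\psi)$ with $\psi$ a $\delta\omega$-psh function, and put $D:=\vol(W)+\delta$. The sheaf $\kk_{Z\cap W}$ is an iterated extension of the complexes $(\pH^a\kk_W)_Z[-a]$. By Theorem \ref{th-sheaf}(i), Proposition \ref{pr-key}(a) and Theorem \ref{th-sheaf}(iii),
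$$b(Z\cap W)\lesssim\sum_{a=0}^m|\pH^a\kk_W|_D\lesssim\vol(W)D^m.$$
The two choices of $\psi$ in Lemma \ref{le-psi} give (ii) and the bound for $b(\Sing W)$. Finally, Poincar\'e duality and the exact sequence for cohomology with compact supports give $b(\Reg W)\le b(W)+b(\Sing W)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dyn}]
Let $\Gamma$ and $A$ be analytic subsets of $X\times X$. Theorem \ref{th-sheaf}(i) and (ii), with $D=1$, give
\begin{equation}\label{eq-inter}
b(\Gamma\cap A)\lesssim\|\kk_\Gamma\|_1\,\|\kk_A\|_1.
\end{equation}
If $f$ is holomorphic, then $\Gamma_f$ is smooth, and its conormal bundle is isomorphic to the pull-back of $T^*X$ by the second projection. So $\|\kk_{\Gamma_f}\|_1$ is the integral over $\Gamma_f$ of a fixed smooth form on $X\times X$, namely a polynomial in the K\"ahler form and in the Segre forms of $T^*X$. Hence $\|\kk_{\Gamma_f}\|_1\lesssim\vol(\Gamma_f)$. Taking $A=\Delta$ in \eqref{eq-inter} gives the first assertion.

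The volume of $\Gamma_{f^N}$ is bounded by a constant times the norm of $(f^N)^*$ on $H^*(X,\R)$. The exponential growth rate of this norm is at most $h_{\rm top}(f)$ by Yomdin's theorem \cite{Yomdin}.

If $f$ is dominant meromorphic, then $\vol(\Gamma_{f^N})$ grows at most exponentially \cite{DS04}. Theorem \ref{th-sheaf}(iii) gives $\|\kk_{\Gamma_{f^N}}\|_1\lesssim\vol(\Gamma_{f^N})^{n+1}$, and we conclude by \eqref{eq-inter}.
\end{proof}

The following two examples show the limits of these statements.

\begin{example}\label{ex-optimal}
Let $0\le i\le m$, and let $Y\subset\P^{i+1}$ be a smooth hypersurface of degree $d$. Put $W:=Y\times\P^{m-i}$ inside $X:=\P^{i+1}\times\P^{m-i}$. Then $\vol(W)$ is proportional to $d$, and
$$b_i(W)=b_{2m-i}(W)\ge b_i(Y)\sim d^{\,i+1}\qquad(d\to\infty).$$
So every exponent in Theorem \ref{th-main} is attained. The Segre embedding gives the same conclusion for Corollary \ref{cor-proj}.
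\end{example}

\begin{example}\label{ex-level}
Let $x_1,\ldots,x_N$ be distinct points of a line $L\subset\P^2$. Let $T_j$ be the pull-back of the Fubini--Study form of $\P^1$ by the projection from $x_j$. It has mass $1$, Lelong number $1$ at $x_j$, and is smooth elsewhere. The current
$$T:=\Big(1-\frac1N\Big)[L]+\frac1N\sum_{j=1}^NT_j$$
has mass less than $2$, while $E_1(T)=\{x_1,\ldots,x_N\}$. So the Betti numbers of $E_t(T)$ cannot be bounded in terms of $t$ and $\|T\|$, and some change of level is necessary in Corollary \ref{cor-lelong}(ii).
\end{example}

\begin{thebibliography}{99}
\small
\bibitem{Arnold} V.~I. Arnold, \emph{Dynamics of complexity of intersections}, Bol. Soc. Brasil. Mat. 21 (1990), 1--10.
\bibitem{BSZ} P. Bleher, B. Shiffman and S. Zelditch, \emph{Universality and scaling of correlations between zeros on complex manifolds}, Invent. Math. 142 (2000), 351--395.
\bibitem{CL} S.-S. Chern and R.~K. Lashof, \emph{On the total curvature of immersed manifolds II}, Michigan Math. J. 5 (1958), 5--12.
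\bibitem{De92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.
\bibitem{De93} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993), 323--374.
\bibitem{DNT} T.-C. Dinh, V.-A. Nguy\^en and T.~T. Truong, \emph{Growth of the number of periodic points for meromorphic maps}, Bull. Lond. Math. Soc. 49 (2017), 947--964.
\bibitem{DS04} T.-C. Dinh and N. Sibony, \emph{Regularization of currents and entropy}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004), 959--971.
\bibitem{DS18} T.-C. Dinh and N. Sibony, \emph{Density of positive closed currents, a theory of non-generic intersections}, J. Algebraic Geom. 27 (2018), 497--551.
\bibitem{DV} Do Duc Thai and D.-V. Vu, \emph{Volume of components of Lelong upper-level sets}, arXiv preprint, January 2023.
\bibitem{Fujiki} A. Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. RIMS 14 (1978), 1--52.
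\bibitem{GVZ} A. Gabrielov, N. Vorobjov and T. Zell, \emph{Betti numbers of semialgebraic and sub-Pfaffian sets}, J. London Math. Soc. 69 (2004), 27--43.
\bibitem{Ginsburg} V. Ginsburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986), 327--402.
\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.
\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{LV} Y. Laszlo and C. Viterbo, \emph{Estimates of characteristic numbers of real algebraic varieties}, Topology 45 (2006), 261--280.
\bibitem{MPT} L. Maxim, L. P\u aunescu and M. Tib\u ar, \emph{Vanishing cohomology and Betti bounds for complex projective hypersurfaces}, Ann. Inst. Fourier 72 (2022), 1705--1731.
\bibitem{Milnor} J. Milnor, \emph{On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. 15 (1964), 275--280.
\bibitem{PZZ} X. Pan, D. Zhang and X. Zhang, \emph{Asymptotic Betti bounds for hypersurfaces in a singular variety}, arXiv:2601.20179.
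\bibitem{QST} W. Sawin, A. Forey, J. Fres\'an and E. Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023), 653--726.
\bibitem{Schurmann} J. Sch\"urmann, \emph{Topology of singular spaces and constructible sheaves}, Birkh\"auser, 2003.
\bibitem{Skoda} H. Skoda, \emph{Sous-ensembles analytiques d'ordre fini ou infini dans $\C^n$}, Bull. Soc. Math. France 100 (1972), 353--408.
\bibitem{SV} S. Su and D.-V. Vu, \emph{Volumes of components of Lelong upper level sets II}, arXiv:2404.14058.
\bibitem{Thom} R. Thom, \emph{Sur l'homologie des vari\'et\'es alg\'ebriques r\'eelles}, in Differential and Combinatorial Topology, Princeton Univ. Press, 1965, 255--265.
\bibitem{Vigny} G. Vigny, \emph{Lelong--Skoda transform for compact K\"ahler manifolds and self-intersection inequalities}, J. Geom. Anal. 19 (2009), 433--451.
\bibitem{WZ} D. Wan and D. Zhang, \emph{Betti number bounds for varieties and exponential sums}, arXiv preprint, 2025.
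\bibitem{Yomdin} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.
\bibitem{Zak} F.~L. Zak, \emph{Castelnuovo bounds for higher-dimensional varieties}, Compos. Math. 148 (2012), 1085--1132.
\end{thebibliography}

\end{document}
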